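\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\ed}{\mathsf e}
\newcommand{\fd}{\mathsf f}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Dispersive estimates outside convex sets]{A uniform dispersive estimate for the Schr\"odinger equation outside convex sets in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the Dirichlet Laplacian on the complement of a closed convex set $K\subset\R^2$. We prove that
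$$\|e^{itH}f\|_{L^\infty}\le C|t|^{-1}\|f\|_{L^1}$$
with an absolute constant $C$. Nothing is assumed about the smoothness, curvature or size of $K$. For compact $K$ with interior points the rate improves to $|t|^{-1}\log^{-2}|t|$ between spaces with logarithmic weights. Consequences include all admissible Strichartz estimates, and a bound for the total field in plane wave scattering which is uniform in the frequency and in the obstacle.
\end{abstract}

\maketitle

\section{Introduction}

In the plane the free Schr\"odinger group is the integral operator
$$
e^{-it\Delta}f(x)=\frac{i}{4\pi t}\int_{\R^2}e^{-i|x-y|^2/4t}f(y)\,dy,
$$
so it maps $L^1$ to $L^\infty$ with norm $(4\pi|t|)^{-1}$. Schlag \cite{Sch} showed that this rate persists on the continuous subspace of $H=-\Delta+V$ when $|V(x)|\les(1+|x|)^{-3-}$ and zero is a regular point of the spectrum. Under the same hypotheses Erdo\u{g}an and Green \cite{EG}, following the weighted $L^2$ theory of Murata \cite{Mur}, obtained the integrable rate
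\begin{equation}\label{EGbound}
\|w^{-1}e^{itH}P_{ac}f\|_{L^\infty}\les\frac{\|wf\|_{L^1}}{|t|\log^2|t|},\qquad |t|>2,\quad w(x)=\log^2(2+|x|).
\end{equation}

The classical scatterer for which zero energy is regular is a Dirichlet obstacle. Here the difficulty lies at high energy. There is no Born series, and one has to control rays that graze the boundary and creep into the shadow. Concave parts of the boundary focus waves, so convexity is the natural hypothesis for a pointwise estimate.

Throughout, $K\subsetneq\R^2$ is closed and convex, $\Omega=\R^2\setminus K$, and $H$ is the Dirichlet realization of $-\Delta$ in $L^2(\Omega)$. Implicit constants are absolute unless indicated by a subscript. We prove the following.

\begin{theorem}\label{thm:main}
For every closed convex set $K\subsetneq\R^2$,
$$
\|e^{itH}f\|_{L^\infty(\Omega)}\les|t|^{-1}\|f\|_{L^1(\Omega)},\qquad t\ne0.
$$
\end{theorem}

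\begin{theorem}\label{thm:weighted}
If $K$ has interior points, has diameter one and contains the origin, then with $w$ as in \eqref{EGbound},
$$
\|w^{-1}e^{itH}f\|_{L^\infty(\Omega)}\les\frac{\|wf\|_{L^1(\Omega)}}{|t|\log^2|t|},\qquad|t|>2.
$$
\end{theorem}

For compact $K$ with interior points, let $\psi(x,\xi)$ be the distorted plane wave. It solves $(\Delta+|\xi|^2)\psi=0$ in $\Omega$, vanishes on $\partial K$, and $\psi-e^{ix\cdot\xi}$ is outgoing.

\begin{corollary}\label{cor}
\textup{(i)} If $\frac1q+\frac1r=\frac12$ and $q>2$, then $\|e^{itH}f\|_{L^q(\R;L^r(\Omega))}\les_q\|f\|_{L^2}$.

\textup{(ii)} If $\phi\in C_c^\infty(0,\infty)$ and $\ell>0$, then
$$\|e^{it\sqrt H}\phi(\sqrt H/\ell)\|_{L^1\to L^\infty}\les_\phi\ell^2(1+\ell|t|)^{-1/2}.$$

\textup{(iii)} If $K$ is compact with interior points, then $|\psi(x,\xi)|\les1$ for all $x\in\Omega$ and $\xi\ne0$.
\end{corollary}

Most of the earlier work on obstacles concerns Strichartz estimates. For smooth strictly convex obstacles they are due to Smith and Sogge \cite{SS} for the wave equation and to Ivanovici \cite{Iv} for the Schr\"odinger equation. Both proofs use the Melrose--Taylor parametrix. For smooth nontrapping obstacles they are known with a loss, or in a restricted range \cite{BGT,BSS}. Nontrapping polygons were treated by Baskin, Marzuola and Wunsch \cite{BMW}, with constants depending on the polygon.

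Pointwise results are fewer. Ford \cite{Fo} treated flat cones, and Li, Smith and Zhang \cite{LSZ} treated radial data outside a ball. Ivanovici and Lebeau \cite{IL} announced dispersive estimates outside smooth strictly convex obstacles in $\R^3$, and showed that they fail outside a ball in dimensions four and higher. We know of no earlier pointwise estimate that allows general degenerate or rough curvature, or whose constant is independent of the obstacle. Part (iii) of the corollary answers a question from the numerical analysis of scattering by convex polygons \cite{CL,HLM}. The bound for $\sup_x|\psi|$ in \cite{HLM} grows like $|\xi|^{1/2}\log^{1/2}|\xi|$, whereas computations suggested boundedness.

Call a convex $N$-gon \emph{equiangular} if its boundary turns by $\beta=2\pi/N$ at each vertex. Theorem~\ref{thm:main} will be deduced from a kernel bound for such polygons.

\begin{theorem}\label{thm:poly}
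There is an absolute constant $N_0$ such that, for every equiangular polygon $K$ with $N\ge N_0$ sides,
\begin{equation}\label{mainineq}
|e^{-\tau H}(x,y)|\les|\tau|^{-1},\qquad \re\tau>0,\quad x,y\in\Omega .
\end{equation}
\end{theorem}

For any $K$, the kernel $e^{-\tau H}(x,y)$ is continuous in $x,y\in\Omega$, holomorphic in $\tau$, and bounded by $(4\pi\re\tau)^{-1}$. For $\tau>0$ it is the free heat kernel times the probability that a Brownian bridge avoids $K$. Hence, by Vitali's theorem, the kernels converge for $\re\tau>0$ when compact sets decrease to $K$, and also along the sequence $K\cap\{|x|\le n\}$. A compact convex $K$ is the decreasing intersection of the equiangular $2^n$-gons, with normals at the angles $2\pi j/2^n$, circumscribed about its $1/n$-neighborhoods. Thus \eqref{mainineq} holds for every closed convex $K$. Letting $\tau\to-it$ gives Theorem~\ref{thm:main}.

To prove \eqref{mainineq} we write the kernel exactly as a superposition of free kernels, indexed by paths along $\partial K$. The tool is the transform of Sommerfeld and Malyuzhinets \cite{Mal}. Exact multiple diffraction series go back to \v{S}\v{t}ov\'{\i}\v{c}ek \cite{St} and Hannay and Thain \cite{HT}, and the transform was applied to polygons by Bernard \cite{Be}. Budaev and Bogy \cite{BB} used random walks in this setting.

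Our contribution is an estimate for the series that is uniform in the polygon. We use that the step from one vertex to the next is a Markov operator, and that the Dirichlet condition makes it act on odd functions. All orders of diffraction can then be summed at once by a maximum principle. Oscillation is needed only on the two segments joining $x$ and $y$ to the obstacle. Since oddness is essential, the proof does not cover the Neumann problem.

\section{The Free Resolvent and the Poisson Kernel of a Strip}

Fix $\kappa>0$. For $\rho>0$ and $u\in\R$ put
$$E_{\rho,u}(\sigma)=e^{-\kappa\rho\cosh(\sigma-u)},\qquad E_\rho=E_{\rho,0}.$$
The kernel of $(\kappa^2-\Delta)^{-1}$ in $\R^2$ is $G_0(|x-y|)$, where
\begin{equation}\label{G0}
G_0(\rho)=\frac1{4\pi}\int_\R E_\rho(\sigma)\,d\sigma=\int_0^\infty e^{-\kappa^2\tau}\,\frac{e^{-\rho^2/4\tau}}{4\pi\tau}\,d\tau .
\end{equation}
For $\ell>0$ define $T_\ell(\rho,u)=(\rho',u')$ by $\rho'e^{\pm u'}=\rho e^{\pm u}+\ell$. Then
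\begin{equation}\label{flight}
E_\ell E_{\rho,u}=E_{\rho',u'},\qquad\rho'\ge\rho+\ell,\qquad\rho'\sinh u'=\rho\sinh u,\qquad|u'|\le|u|.
\end{equation}
With the notation $[\rho_1,\rho_2;v]=(\rho_1^2+\rho_2^2+2\rho_1\rho_2\cosh v)^{1/2}$, we also have
\begin{equation}\label{pair}
\frac1{4\pi}\int_\R E_{\rho_1,u}E_{\rho_2,v}\,d\sigma=G_0([\rho_1,\rho_2;u-v]).
\end{equation}

Let $0<\beta\le\pi/2$, $\Theta=\pi+\beta$ and $a=\Theta/\pi$. The Poisson kernel of the strip $\{(\vt,\sigma):0<\vt<\Theta\}$, at distance $p$ from a side, is
$$
P_p(\sigma)=\frac1{2\Theta}\,\frac{\sin(p/a)}{\cosh(\sigma/a)-\cos(p/a)},\qquad0<p<\Theta .
$$
It is positive, even, decreasing in $|\sigma|$, and has integral $1-p/\Theta$. In particular $P_\beta+P_\pi$ is a probability density. The Dirichlet Green function of the strip is
\begin{equation}\label{Gamma}
\Gamma(\vt,\vt';\sigma)=\frac1{4\pi}\log\frac{\cosh\frac\sigma a-\cos\frac{\vt+\vt'}a}{\cosh\frac\sigma a-\cos\frac{\vt-\vt'}a}
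=\frac12\int_{|\vt-\vt'|}^{\Theta-|\Theta-\vt-\vt'|}P_p(\sigma)\,dp .
\end{equation}
We write $Q_p=\partial_\sigma P_p$, which is odd. Direct differentiation gives
\begin{equation}\label{Pbounds}
|\partial_\sigma^jP_p(\sigma)|\les p\,e^{-2|\sigma|/3}\min(p+|\sigma|,1)^{-2-j},\qquad 0\le j\le3,
\end{equation}
and therefore
\begin{equation}\label{moments}
\int|Q_p|\,dv\les p^{-1},\qquad\int|Q_p|\,|\sinh v|^{1/4}dv\les p^{-3/4},\qquad\int|vQ_p|\,dv\les1 .
\end{equation}

The next lemma contains all the oscillation needed for Theorem~\ref{thm:poly}.

\begin{lemma}\label{lem:osc}
Let $\re A\ge0$, $A\neq0$, $0<p<\Theta$ and $u\in\R$. Then
\begin{align}
\Big|\int Q_p(v)e^{-A\cosh(u-v)}dv\Big|&\les p^{-1}\min\big\{1,\ |pA\sinh u|^{1/4},\ |p^2A\cosh u|^{-1/4}\big\},\label{osc1}\\
\Big|\int Q_p'(v)e^{-A\cosh v}dv\Big|&\les p^{-2}\min\big\{|p^2A|^{1/4},\ |p^2A|^{-1/2}\big\}.\label{osc2}
\end{align}
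\end{lemma}

\begin{proof}
The first bound in \eqref{osc1} follows from \eqref{moments}. So does the second, since $Q_p$ is odd and
$$|e^{-A\cosh(u-v)}-e^{-A\cosh(u+v)}|\les|A\sinh u\sinh v|^{1/4}.$$
For the first bound in \eqref{osc2}, use $\int Q_p'=0$ and $|e^{-A\cosh v}-e^{-A}|\les|A(\cosh v-1)|^{1/4}$.

If $\cosh v\ge m$ on an interval $I$, then $|\int_Ie^{-A\cosh v}dv|\les|Am|^{-1/2}$. Indeed, the part of $I$ where $|A\sinh v|\le|Am|^{1/2}$ has length at most $2|Am|^{-1/2}$, and on the rest we integrate by parts. Consequently
$$
\Big|\int_0^ve^{-A\cosh(u-v')}dv'\Big|\les|A\cosh u|^{-1/2}e^{|v|/2}.
$$
Integrating by parts against this primitive and using \eqref{Pbounds}, we bound the integral in \eqref{osc1} by $p^{-2}|A\cosh u|^{-1/2}$ and the one in \eqref{osc2} by $p^{-3}|A|^{-1/2}$. The third bound in \eqref{osc1} follows by taking a geometric mean with the first.
\end{proof}

\section{Resolvent Expansion Outside a Polygon}

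In Sections 3--5, $K$ is an equiangular $N$-gon with $N$ large. For a directed edge $\ed$ we denote by $|\ed|$ its length, by $\bar\ed$ the reversed edge, and by $\ed^+$ the next edge in the same direction around $\partial K$.

If $\ed$ starts at the vertex $w$, we use polar coordinates $(r,\vt)$ about $w$ in which $\ed$ lies on $\vt=0$ and the other edge at $w$ lies on $\vt=\Theta$. By convexity the sector $0<\vt<\Theta$ is contained in $\Omega$. We say that $w$ is \emph{visible} from $x$ if $x$ is in this sector. In that case $x$ has coordinates $(\rho_x,\vt_x)$, and we put
$$
I_\ed(x)=\big(|\pi-\vt_x|,\ \Theta-|\beta-\vt_x|\big).
$$
Otherwise $I_\ed(x)=\emptyset$. Passing to the other edge at $w$ reflects both the angle and this interval by $\vt\mapsto\Theta-\vt$. When the choice does not matter we write $I_w(x)$.

For an edge $\ed$, let $x_\ed$ be whichever of $x$ and its mirror image in the line of $\ed$ lies on the same side of that line as $K$. Let $C_\ed\subset\Omega$ be the region beyond $\ed$ as seen from $x_\ed$. It is bounded by $\ed$ and two rays. At a visible vertex, the rays that belong to the two adjacent edges point in the directions of the endpoints of $I_w(x)$. At an invisible vertex the two rays coincide. By continuity it suffices to prove \eqref{mainineq} when $x$ and $y$ lie on no line containing an edge and $y$ lies on none of these rays. We assume this from now on.

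Let $U$ be the kernel $(H+\kappa^2)^{-1}(\cdot,y)$. Then $0\le U\le G_0(|\cdot-y|)$, and $U$ and $\nabla U$ decay exponentially. Near a vertex, separation of variables gives $U=O(r^{1/a})$ and $\nabla U=O(r^{1/a-1})$. In the coordinates attached to $\ed$, define
$$
Z_\ed(\vt,\sigma)=\int_0^\infty E_r(\sigma)U(r,\vt)\frac{dr}r,\qquad
W_\ed=-\partial_\sigma Z_\ed=\kappa\sinh\sigma\int_0^\infty E_r(\sigma)U(r,\vt)\,dr ,
$$
and set $b_\ed(\sigma)=W_\ed(0,\sigma)$. Convolutions are taken in $\sigma$. Terms involving $\vt_y$ are omitted when the vertex is not visible from $y$.

\begin{lemma}\label{lem:strip}
Let $\fd$ be the other edge starting at the initial vertex of $\ed$. Then
\begin{align}
-(\partial_\vt^2+\partial_\sigma^2)Z_\ed&=E_{\rho_y}(\sigma)\,\delta(\vt-\vt_y),\label{Zeq}\\
W_\ed(\vt,\cdot)&=P_\vt*b_\ed+P_{\Theta-\vt}*b_\fd-\partial_\sigma\Gamma(\vt,\vt_y;\cdot)*E_{\rho_y},\label{Wrep}\\
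b_\ed&=E_{|\ed|}\,W_{\bar\ed}(\pi,\cdot).\label{link}
\end{align}
\end{lemma}

\begin{proof}
In polar coordinates,
$$\partial_\vt^2U=-\big((r\partial_r)^2-\kappa^2r^2\big)U-r\,\delta(r-\rho_y)\delta(\vt-\vt_y).$$
Also $((r\partial_r)^2-\kappa^2r^2)E_r=\partial_\sigma^2E_r$. Two integrations by parts in $r$ give \eqref{Zeq}. The function $W_\ed$ is bounded and continuous on the closed strip, because $U$ is bounded near the vertex and uniformly integrable along rays. By \eqref{Zeq}, the sum $W_\ed+\partial_\sigma\Gamma*E_{\rho_y}$ is a bounded harmonic function with boundary values $b_\ed$ and $b_\fd$. This proves \eqref{Wrep}. Finally, the ray $\vt=0$ first runs along $\ed$, where $U=0$, and then continues as the ray $\vt=\pi$ attached to $\bar\ed$. This is \eqref{link}.
\end{proof}

On functions of a directed edge and of $(\rho,u)$, we define the Markov operator
\begin{multline*}
\cM F(\ed,\rho,u)=\int P_\beta(v)F\big(\ed^+,T_{|\ed^+|}(\rho,u+v)\big)dv\\
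+\int P_\pi(v)F\big(\bar\ed,T_{|\ed|}(\rho,u+v)\big)dv .
\end{multline*}
Given a function $\cK(\rho)$, directed edges $\ed,\fd$, and angles $\vt\in I_\ed(x)$, $\vt'\in I_\fd(y)$, put
\begin{align}
F(\ed',\rho,u)&=\one_{\ed'=\bar\fd}\int Q_{\vt'}(v)\,\cK([\rho,\rho_y;u-v])\,dv,\label{Fdef}\\
J&=\sum_{n\ge0}\int Q_\vt(u)\,(\cM^nF)\big(\ed,T_{|\ed|}(\rho_x,u)\big)\,du .\label{Jdef}
\end{align}
Here $\rho_x$ is measured from the initial vertex of $\ed$, and $\rho_y$ from that of $\fd$. Each application of $\cM$ increases $\rho$ by at least the shortest side length. Hence the series converges absolutely when $\cK$ decays exponentially.

\begin{prop}\label{prop:exp}
Let $\re\tau>0$, $z=1/(4\tau)$ and $\cK(\rho)=e^{-z\rho^2}$. Then $4\pi\tau e^{-\tau H}(x,y)=D_0+D_1+D_2$, where
\begin{align*}
D_0&=\cK(|x-y|)-\sum_{\ed:\,y\in C_\ed}\cK(|x_\ed-y|)-\sum_{w:\,\vt_y\in I_w(x)}\cK(\rho_x+\rho_y),\\
D_1&=-\sum_w\int_{I_w(x)}\int_\R\partial_v^2\Gamma(\vt,\vt_y;v)\,\cK([\rho_x,\rho_y;v])\,dv\,d\vt,\\
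D_2&=\frac12\sum_{\ed,\fd}\int_{I_\ed(x)}\int_{I_\fd(y)}J\,d\vt'\,d\vt .
\end{align*}
Edges are undirected in $D_0$ and directed in $D_2$. Moreover, $J$ is unchanged when $(x,\ed,\vt)$ and $(y,\fd,\vt')$ are interchanged.
\end{prop}

\begin{proof}
We first show that $U(x)=D_0+D_1+D_2$ when $\cK=G_0$. With $n$ the normal pointing into $\Omega$, Green's formula gives
$$
U(x)=G_0(|x-y|)-\sum_\ed\int_\ed G_0(|x_\ed-\cdot|)\,\partial_nU ,
$$
since $x$ and $x_\ed$ are at the same distance from each point of $\ed$. Now apply Green's identity to $U$ and $G_0(|x_\ed-\cdot|)$ in $C_\ed$. The second function has zero normal derivative on the two rays. So the integral over $\ed$ equals $G_0(|x_\ed-y|)\one_{y\in C_\ed}$ plus the integrals over the rays of $G_0$ times the outward normal derivative of $U$.

The ray integrals cancel at invisible vertices. At a visible vertex put
$$\Phi(\vt)=\frac1{4\pi}\int E_{\rho_x}(\sigma)Z_\ed(\vt,\sigma)\,d\sigma .$$
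By \eqref{G0}, $\Phi'(\vt)=\int_0^\infty G_0(\rho_x+r)\,\partial_\vt U\,dr/r$. Hence the two rays contribute to $U(x)$ the increment of $\Phi'$ across $I_w(x)$. By \eqref{Zeq},
$$
\Phi''=\frac1{4\pi}\int E_{\rho_x}\partial_\sigma W_\ed\,d\sigma-G_0(\rho_x+\rho_y)\,\delta(\vt-\vt_y).
$$
The delta function completes $D_0$. Insert \eqref{Wrep} in the integral. By \eqref{pair}, its last term produces $D_1$. Since $Q_\vt$ is odd, the other two terms, summed over the vertices, give
\begin{equation}\label{rest}
-\frac1{4\pi}\sum_\ed\int_{I_\ed(x)}\int(Q_\vt*E_{\rho_x})\,b_\ed\,d\sigma\,d\vt .
\end{equation}

Let $\mathcal B(\ed,\rho,u)=\frac1{4\pi}\int E_{\rho,u}(\sigma)W_{\bar\ed}(\pi,\sigma)\,d\sigma$. By \eqref{link} and \eqref{flight}, the quantity \eqref{rest} equals
$$-\sum_\ed\int_{I_\ed(x)}\int Q_\vt(u)\,\mathcal B\big(\ed,T_{|\ed|}(\rho_x,u)\big)\,du\,d\vt .$$
From \eqref{Wrep} and \eqref{Gamma} we have
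$$
W_{\bar\ed}(\pi,\cdot)=P_\beta*b_{\ed^+}+P_\pi*b_{\bar\ed}-\frac12\int_{I_{\bar\ed}(y)}Q_{\vt'}*E_{\rho_y}\,d\vt' .
$$
In view of \eqref{link}, this says that $\mathcal B=\cM\mathcal B-\frac12\sum_\fd\int_{I_\fd(y)}F\,d\vt'$. Since $|\mathcal B|$ is bounded by a multiple of $G_0(\rho)$, we have $\cM^n\mathcal B\to0$. Iteration shows that \eqref{rest} is $D_2$.

Written in the variable $\sigma$, $4\pi J$ is the sum of
$$
\int(Q_\vt*E_{\rho_x})\,E_{|\ed_0|}\,P^{(1)}*\Big(E_{|\ed_1|}\cdots P^{(n)}*\big(E_{|\ed_n|}\,(Q_{\vt'}*E_{\rho_y})\big)\Big)d\sigma
$$
over all paths from $\ed_0=\ed$ to $\ed_n=\bar\fd$. At each step either $\ed_j=\ed_{j-1}^+$ and $P^{(j)}=P_\beta$, or $\ed_j=\bar\ed_{j-1}$ and $P^{(j)}=P_\pi$. These kernels are even, so reversing the paths proves the symmetry of $J$.

In all of these identities $\kappa$ enters only through $\cK=G_0$. In $D_1$ we may move both derivatives onto $\cK$, and then all sums and integrals converge absolutely. By \eqref{G0} and uniqueness for the Laplace transform in $\kappa^2$, the proposition holds for $\tau>0$. Both sides are holomorphic for $\re\tau>0$.
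\end{proof}

It remains to bound $D_0$, $D_1$ and $D_2$ by absolute constants.

\section{Proof of Theorem~\ref{thm:poly} for Reflected and Singly Diffracted Waves}

We convert sums over vertices into integrals over supporting lines. Let $\mathbf t=(\cos\vp,\sin\vp)$ and $\mathbf n=(-\sin\vp,\cos\vp)$. Apart from $N$ exceptional values of $\vp$, the function $\zeta\mapsto\zeta\cdot\mathbf n$ is maximized over $K$ at a single vertex $w(\vp)$. When $\vp$ increases through an exceptional value, we let this point slide along the corresponding edge, in the direction $-\mathbf t$. Write
$$
x-w(\vp)=\rho_x(\cos p_x\,\mathbf t+\sin p_x\,\mathbf n),\qquad\eta_x=\sin p_x,\qquad d_x=\rho_x\eta_x .
$$
The height $d_x$ of $x$ above the supporting line is continuous in $\vp$. The set $\Lambda_x=\{d_x>0\}$ is an arc, on which we take $0<p_x<\pi$. At a vertex and during a slide of length $ds$ we have, respectively,
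\begin{equation}\label{motion}
d\rho_x=0,\quad dp_x=-d\vp;\qquad\qquad d\rho_x=\cos p_x\,ds,\quad dp_x=-\frac{\sin p_x}{\rho_x}\,ds .
\end{equation}
Thus $p_x$ decreases along $\Lambda_x$, with slope $-1$ and downward jumps. In particular,
\begin{equation}\label{etaint}
\int_{\Lambda_x}\eta_x^{-\gamma}\,d\vp\les_\gamma1,\qquad\gamma<1 .
\end{equation}

Measure $\vt$ counterclockwise at $w=w(\vp)$, and let $\theta\in(0,\beta)$ be the angle of $\mathbf t$ in these coordinates. Then $\vt_x=p_x+\theta$. Set
$$\vt=\pi-p_x+\theta=\pi-\vt_x+2\theta .$$
As $\vp$ runs over the part of $\Lambda_x$ where $w(\vp)=w$, this angle runs over $I_w(x)$, and
\begin{equation}\label{change}
d\vt=2\,d\vp,\qquad\min(\vt,\Theta-\vt)\ge\eta_x .
\end{equation}

\begin{prop}\label{prop:single}
We have $|D_0|+|D_1|\les1$.
\end{prop}

\begin{proof}
The $\vp$ for which $w(\vp)$ is visible from $y$ form an arc $\Lambda_y'\supset\Lambda_y$. The exceptional values in its interior belong to $\Lambda_y$. On $\Lambda_y'$ we take $p_y=\vt_y-\theta$. The intersection $\Lambda_x\cap\Lambda_y'$ has at most two components. On each of them
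$$\nu:=\vt-\vt_y=\pi-p_x-p_y$$
increases with slope $2$ and upward jumps, by \eqref{motion}.

Consider the terms of $D_0$. If $\vt_y\in I_w(x)$, then $\nu$ vanishes at the vertex $w$. If $y\in C_\ed$ and $x_\ed\neq x$, then $\nu$ vanishes during the slide along $\ed$. By monotonicity there are at most two terms of these kinds. If $y\in C_\ed$ and $x_\ed=x$, then the segment from $x$ to $y$ leaves $K$ through $\ed$, and there is at most one such edge. Hence $|D_0|\le4$.

For $D_1$, use \eqref{Gamma}, apply \eqref{osc2} with $A=2z\rho_x\rho_y$, and integrate over $p\ge|\nu|$. This gives
$$
|D_1|\les\int_{\Lambda_x\cap\Lambda_y'}\min\big\{|z\rho_x\rho_y\nu^2|^{1/4},\,|z\rho_x\rho_y\nu^2|^{-1/2}\big\}\frac{d\vp}{|\nu|}.
$$
The set $|\nu|\ge1$ contributes $O(1)$. Where $0<|\nu|<1$, put $S=|z|\rho_x\rho_y\sin^2(\nu/2)$. By \eqref{motion}, at a vertex and during a slide we have, respectively,
$$
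d\log S=2\cot(\nu/2)\,d\vp,\qquad
d\log S=\Big(\frac1{\rho_x}+\frac1{\rho_y}\Big)\frac{\cos((p_x-p_y)/2)}{\sin(\nu/2)}\,ds .
$$
Both have the sign of $\nu$. So $S$ is monotone on each of the at most four arcs under consideration, and $d\vp/|\nu|\les|dS|/S$ there. Their contribution is at most a multiple of $\int_0^\infty\min(S^{1/4},S^{-1/2})\,dS/S$.
\end{proof}

\section{Proof of Theorem~\ref{thm:poly} for Multiply Diffracted Waves}

\begin{prop}\label{prop:multi}
If $N$ is larger than an absolute constant, then $|D_2|\les1$.
\end{prop}

The proof rests on the following bound for the Green function of $\cM$ on odd functions. Note that it is pointwise in both edges, and that it does not involve $N$ or the side lengths.

\begin{lemma}\label{lem:green}
Let $g:(0,\infty)\to(0,\infty)$ be such that $\xi\mapsto\log g(e^\xi)$ is concave and $\frac14$-Lipschitz, and suppose that $g^*(Y):=\int_Y^\infty g(Y')\,dY'/Y'$ is finite. Let $F(\ed,\rho,u)$ be odd in $u$ and supported on a single directed edge, with $|F|\le g(\rho\sinh|u|)$ for $\rho\ge\rho_0$. Then
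$$
\sum_{n\ge0}|\cM^nF(\ed,\rho,u)|\les g(\rho\sinh|u|)+|u|\,g^*(\rho)
$$
for all $\ed$, all $\rho\ge\rho_0$ and all $u\neq0$.
\end{lemma}

We postpone its proof to the end of the section.

\begin{proof}[Proof of Proposition~\ref{prop:multi}]
By \eqref{change},
$$|D_2|\les\int_{\Lambda_x}\int_{\Lambda_y}\max|J|\,d\vp'\,d\vp,$$
where the maximum is over the two edges starting at $w(\vp)$ and the two starting at $w(\vp')$. Write $\eta=\eta_x(\vp)$, $\eta'=\eta_y(\vp')$ and
$$
X=|z|\,d_x(\vp)\,d_y(\vp'),\qquad m=\min(\eta/\eta',\eta'/\eta).
$$
For each choice of edges we have $\vt\ge\eta$ and $\vt'\ge\eta'$.

The function $F$ in \eqref{Fdef} is odd in $u$. Let $c=|z|\rho_y$ and $Y=\rho\sinh|u|$. The right side of \eqref{osc1} decreases in $p$, and $\rho\cosh u\ge\max(\rho_x,Y)$ when $\rho\ge\rho_x$. Hence for such $\rho$ we have $\eta'|F|\les g_1(Y)$ and $\eta'|F|\les g_2(Y)$, where
$$
g_1(Y)=\min\big\{1,(c\eta'Y)^{1/4},(c\eta'^2Y)^{-1/4}\big\},\qquad g_2(Y)=\big(c\eta'^2\max(\rho_x,Y)\big)^{-1/4}.
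$$
Both satisfy the hypotheses of Lemma~\ref{lem:green}, and
$$g_1^*\les\log(2/\eta'),\qquad g_2^*(\rho_x)=4(c\eta'^2\rho_x)^{-1/4}.$$
By \eqref{flight}, the bound in that lemma does not increase when $(\rho,u)$ is replaced by $T_\ell(\rho,u)$. Therefore \eqref{Jdef} and \eqref{moments} give
$$
\eta\eta'|J|\les X^{1/4}+\eta\log(2/\eta'),\qquad\eta\eta'|J|\les X^{-1/4}(\eta/\eta')^{1/4}.
$$
By the symmetry of $J$, both bounds also hold with $\eta$ and $\eta'$ interchanged. The smaller of $\eta\log(2/\eta')$ and $\eta'\log(2/\eta)$ is $O((\eta\eta')^{1/4})$. Thus
\begin{align*}
\eta\eta'|J|&\les(\eta\eta')^{1/4}+\min\{X^{1/4},X^{-1/4}m^{1/4}\}\\
&\le(\eta\eta')^{1/4}+\min(X,X^{-1})^{1/8}m^{1/16}.
\end{align*}

We integrate this against $d\vp\,d\vp'/(\eta\eta')$. The first term is handled by \eqref{etaint}. So is the second on the set where $\max(\eta,\eta')\ge\frac12$, because $m\les\eta\eta'$ there.

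The remaining set consists of at most four products of arcs, on each of which $\cot p_x$ and $\cot p_y$ have fixed signs. By \eqref{motion}, between exceptional values,
$$\partial_\vp\log d_x=\partial_\vp\log\eta_x=-\cot p_x .$$
Moreover, $d_x$ is continuous and the jumps of $\eta_x$ have the sign of $-\cot p_x$. So each arc can be oriented so that $d_x$ and $\eta_x$ both increase strictly, and likewise for $y$. It follows that
$$(\vp,\vp')\mapsto\big(\log X,\ \log(\eta/\eta')\big)$$
is injective on each product. Indeed, if $X$ is fixed and $\vp$ advances, then $\vp'$ must recede, and $\eta/\eta'$ increases. This map is piecewise smooth, with Jacobian of absolute value $2|\cot p_x\cot p_y|\ge1/(\eta\eta')$. The remaining contribution is therefore at most
$$4\int_{\R^2}e^{-|s|/8-|s'|/16}\,ds\,ds' .\qedhere$$
\end{proof}

Before proving Lemma~\ref{lem:green} we study a single step. If $f$ is odd and $P$ is even, then for $u>0$
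\begin{equation}\label{odd}
P*f(u)=\int_0^\infty\big(P(u-v)-P(u+v)\big)f(v)\,dv .
\end{equation}
For $P=P_\beta$ and $P=P_\pi$ this kernel is nonnegative. Inequalities between odd functions will always refer to $u>0$. They are preserved by these two convolutions and by composition with $T_\ell$, and hence by $\cM$.

\begin{lemma}\label{lem:step}
There are absolute constants $u_1\in(0,1]$ and $C$ with the following property. If $\beta\le u_1$, $|\delta|\le\frac14$ and $s(u)=\sgn(u)|\sinh u|^\delta$, then
$$
(1+\beta)P_\beta*s+3P_\pi*s\le(1+C\beta\one_{u\ge u_1})\,s .
$$
\end{lemma}

\begin{proof}
Let $P^\circ_p$ be the Poisson kernel of the strip of width $\pi/2$. Restricting harmonic functions to this narrower strip gives $P_\beta=P^\circ_\beta+R$, where $R=P^\circ_{\pi/2-\beta}*P_{\pi/2}$. From the explicit kernels,
$$|R|+|R'|+|P_\pi|+|P_\pi'|\les\beta e^{-|v|/2}.$$
The functions $R*s$ and $P_\pi*s$ are odd, so
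\begin{equation}\label{smoothpart}
|R*s(u)|+|P_\pi*s(u)|\les\beta\min(u,1)e^{\delta u}\les\beta s(u).
\end{equation}

For $u>0$ and $0\le\vt\le\pi/2$, let $\alpha=\arg\sinh(u+i\vt)\in[0,\pi/2]$ and $\xi=1-2\alpha/\pi$. The function
$$
\tilde s(\vt,u)=|\sinh(u+i\vt)|^\delta\,\frac{\sin(\delta\pi\xi/2)}{\sin(\delta\pi/2)},
$$
interpreted as $\xi$ when $\delta=0$, is harmonic and nonnegative in this half-strip. It equals $s$ on $\vt=0$. Hence it dominates the Poisson integral of $s$ in the half-strip, that is, $P^\circ_\beta*s\le\tilde s(\beta,\cdot)$.

At $\vt=\beta$ we have
$$|\sinh(u+i\beta)|=\sinh u\,\frac{\cos\beta}{\cos\alpha},\qquad\tan\alpha=\frac{\tan\beta}{\tanh u}.$$
In particular $1\le\cos\beta/\cos\alpha\le1/\xi$. The ratio of sines is at most $\xi^{1/2}$, since $t\cot t\ge\frac12$ for $|t|\le\pi/8$. Therefore, for some absolute $c_0>0$,
$$
P^\circ_\beta*s\le\xi^{1/4}s\le\Big(1-\frac\alpha{2\pi}\Big)s\le\big(1-c_0\min(1,\beta/u)\big)s .
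$$
Together with \eqref{smoothpart}, this bounds the left side in the lemma by $(1+C\beta-c_0\min(1,\beta/u))s$. It suffices to take $u_1=\min(1,c_0/C)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:green}]
We construct a supersolution. Let $\hat g(\rho,u)=\sgn(u)g(\rho\sinh|u|)$. By \eqref{flight} it is invariant under every $T_\ell$. Fix $\rho$ and $u>0$. By the concavity hypothesis there is $|\delta|\le\frac14$ such that $\hat g(\rho,v)\le\hat g(\rho,u)s(v)/s(u)$ for all $v>0$. So Lemma~\ref{lem:step} and \eqref{odd} give, with convolution in $u$,
\begin{equation}\label{gstep}
(1+\beta)P_\beta*\hat g+3P_\pi*\hat g\le\hat g+C\beta\hat g\one_{u\ge u_1}.
\end{equation}

To absorb the last term, define
$$h(\rho,u)=\int_0^ug^*(\rho e^{|v|})\,dv .$$
This function is odd in $u$. For $u>0$ it increases in $u$ and decreases in $\rho$, so $h\circ T_\ell\le h$. It also satisfies $h\le ug^*(\rho)$ and $\partial_u^2h=-g(\rho e^u)$. With $P=P_\beta+P_\pi$, and suppressing $\rho$,
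$$
(h-P*h)(u)=\int_0^\infty P(v)\big[2h(u)-h(u+v)-h(u-v)\big]dv .
$$
For $v\le u$ the bracket is nonnegative by concavity. For $v>u$ it is nonnegative because $h(v+u)-h(v-u)\le h(2u)\le2h(u)$. If $u\ge u_1$ and $v\le u_1/2$, the bracket is $\gtrsim v^2g(\rho e^u)\gtrsim v^2\hat g(\rho,u)$, and $P(v)\ge P_\pi(v)\gtrsim\beta$. Hence
\begin{equation}\label{hstep}
h-P*h\gtrsim\beta\hat g\one_{u\ge u_1}.
\end{equation}

Let $j(\ed)\in\{0,\dots,N-1\}$ be the number of steps $\ed\mapsto\ed^+$ needed to reach, in either orientation, the edge that supports $F$. Put $\chi(\ed)=\exp(-j(\ed)/N)$. If $j(\ed)\ge1$, then $\chi(\ed^+)\le(1+\beta)\chi(\ed)$ and $\chi(\bar\ed)\le3\chi(\ed)$. If $j(\ed)=0$, then $\chi(\ed)=\chi(\bar\ed)=1$ and $\chi(\ed^+)\le\frac12$. So \eqref{gstep} implies
$$
\cM(\chi\hat g)\le\chi\hat g-\tfrac12\hat g\one_{j=0}+C\beta\hat g\one_{u\ge u_1}.
$$
Since $\cM h\le P*h$, it follows from \eqref{hstep} that $\mathcal H=\chi\hat g+C_1h$, with $C_1$ a large absolute constant, satisfies
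$$\mathcal H-\cM\mathcal H\ge\tfrac12\hat g\one_{j=0},\qquad\mathcal H\ge0 .$$
Telescoping gives $\sum_n\cM^n(\hat g\one_{j=0})\le2\mathcal H$. Finally, $|\cM^nF|\le\cM^n(\hat g\one_{j=0})$ for $u>0$ and $\rho\ge\rho_0$, by \eqref{odd} and because $\cM$ only increases $\rho$.
\end{proof}

Propositions~\ref{prop:exp}, \ref{prop:single} and \ref{prop:multi} prove Theorem~\ref{thm:poly}, and with it Theorem~\ref{thm:main}.

\section{Proof of Corollary~\ref{cor} and Theorem~\ref{thm:weighted}}

For compact $K$ with interior points we use the standard eigenfunction expansion \cite{Wil}. The map
$$\mathcal Ff(\xi)=\frac1{2\pi}\int_\Omega\overline{\psi(x,\xi)}f(x)\,dx$$
is unitary and transforms $H$ into multiplication by $|\xi|^2$. Moreover, $e^{itH}f-e^{-it\Delta}f_0\to0$ in $L^2$ as $t\to+\infty$, where $f_0$ has unitary Fourier transform $\mathcal Ff$. We write $B_R$ for the disc $\{|x|<R\}$.

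\begin{proof}[Proof of Corollary~\ref{cor}]
Part (i) follows from Theorem~\ref{thm:main} by the $TT^*$ argument \cite{KT}.

For (ii) we may rescale to $\ell=1$. By Fourier inversion,
$$\phi(\sqrt\mu)e^{it\sqrt\mu}=\int c_t(s)e^{-(1+is)\mu}ds .$$
Stationary phase gives $|c_t(s)|\les_\phi(1+|t|)^{-1/2}$ when $|s|$ is comparable to $|t|$, and $|c_t(s)|\les_\phi(1+|t|+|s|)^{-2}$ otherwise. Now apply \eqref{mainineq}, which holds for all convex $K$, with $\tau=1+is$.

For (iii) let $f\in C_c^\infty(\Omega)$. By the asymptotics of the free evolution, $\mathcal Ff(\xi)$ is the $L^2$ limit of $-2it\,e^{it|\xi|^2}(e^{itH}f)(-2t\xi)$ as $t\to+\infty$. Theorem~\ref{thm:main} gives $|\mathcal Ff|\les\|f\|_{L^1}$ almost everywhere, and then for all $\xi\neq0$ by continuity. The claim follows by duality.
\end{proof}

For Theorem~\ref{thm:weighted} we need derivatives of $\psi$ in the frequency. Let $K$ be as in that theorem.

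\begin{lemma}\label{lem:hol}
There is an absolute $c>0$ with the following property. Let $R\ge1$, $\lambda_0\ge1/R$, $|\omega|=1$ and $x\in\Omega\cap B_R$. Then $\lambda\mapsto\psi(x,\lambda\omega)$ extends holomorphically to $|\lambda-\lambda_0|<c/R$, and $|\psi|\les\lambda_0R$ there. If $R=1/\lambda_0\ge2$, then $|\psi|\les\log(2+|x|)/\log R$ there.
\end{lemma}

\begin{proof}
For the first claim, rescale so that $R=1$, $K\subset\overline{B_1}$ and $\lambda_0\ge1$. Let $\cR(\lambda)$ be the outgoing resolvent $(H-(\lambda+i0)^2)^{-1}$, cut off to $B_4$ on both sides, and let $\cR_0(\lambda)$ be its free counterpart. Since $K$ is star-shaped, the estimate of Chandler-Wilde and Monk \cite[Section 3]{CM} gives
$$\lambda_0\|\cR(\lambda_0)\|+\|\nabla\cR(\lambda_0)\|\les1$$
in the operator norm on $L^2$, with a constant independent of $K$. The operator $\cR_0$ is holomorphic for $|\lambda-\lambda_0|<\frac12$ and obeys the same bound there.

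We continue $\cR$ by the argument of Vodev \cite{Vod}; see also \cite{CDY}. Take $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and let
$$L=[-\Delta,\chi],\qquad S=1-\chi-L\cR(\lambda_0).$$
For real $\lambda$, Vodev's identity reads
\begin{multline*}
\cR(\lambda)-\cR(\lambda_0)=(\lambda^2-\lambda_0^2)\cR(\lambda)\chi(2-\chi)\cR(\lambda_0)\\
+\big(1-\chi+\cR(\lambda)L\big)\big(\cR_0(\lambda)-\cR_0(\lambda_0)\big)S .
\end{multline*}
It has the form $\cR(\lambda)(1-A(\lambda))=B(\lambda)$, with $A$ and $B$ holomorphic. For $|\lambda-\lambda_0|<\frac14$ we have $\|A\|\les|\lambda-\lambda_0|$ and $\|B\|\les\lambda_0^{-1}$, and $B$ maps into $H^1$ functions that vanish on $\partial K$. So $\cR$ continues to $|\lambda-\lambda_0|<c$, with $\|\cR\|\les\lambda_0^{-1}$.

Hence $\psi=(1-\chi)e^{i\lambda\omega\cdot x}+\cR(\lambda)Le^{i\lambda\omega\cdot x}$ continues as a solution of the Dirichlet problem in $B_4\setminus K$, with $\|\psi\|_{L^2(B_4)}\les1$. Extended by zero, it satisfies $-\Delta|\psi|\le|\lambda|^2|\psi|$. The local bound for subsolutions on discs of radius $1/\lambda_0$ gives $|\psi|\les\lambda_0$ in $B_2$.

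For the second claim we return to the original scale. In $B_R\setminus K$ we now have $|\psi|\les1$ and $-\Delta|\psi|\les R^{-2}$. Let $\mathfrak g$ be the Green function of $\Omega$ with pole at infinity. Since $K\subset\overline{B_1}$ has logarithmic capacity at least $\frac14$,
$$\log|x|\le\mathfrak g(x)\le\log(4+4|x|).$$
The maximum principle gives $|\psi|\le C_1\mathfrak g/\log R+C_2(1-|x|^2)/R^2$ for suitable absolute constants $C_1$ and $C_2$. This implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $t>2$ and $R=2+|x|+|y|$. Since $\log^2R\les w(x)w(y)$, it suffices to bound the kernel of $e^{itH}$ by $\log^2R/(t\log^2t)$. For $t\le R^4$ this follows from Theorem~\ref{thm:main}, so assume that $t\ge R^4$.

With a smooth dyadic partition of unity, the kernel is the sum over $\ell\in2^{\mathbb Z}$ of
$$
I_\ell=\frac1{4\pi^2}\int_0^\infty e^{it\lambda^2}\lambda\,\phi(\lambda/\ell)\,\mathcal E(\lambda)\,d\lambda,\qquad
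\mathcal E(\lambda)=\int_{S^1}\psi(x,\lambda\omega)\overline{\psi(y,\lambda\omega)}\,d\omega ,
$$
where $\phi$ is supported in $[\frac12,2]$. Lemma~\ref{lem:hol} and the Cauchy estimates give, for $0\le j\le5$,
$$
|\partial_\lambda^j\mathcal E|\les\lambda^{-j}\frac{\log^2R}{\log^2\lambda}\quad\Big(\lambda\le\frac1R\Big),\qquad
|\partial_\lambda^j\mathcal E|\les R^j(\lambda R)^2\quad\Big(\lambda\ge\frac1{4R}\Big).
$$

If $\ell\le1/(2R)$, at most two integrations by parts yield
$$|I_\ell|\les\ell^2(1+\ell^2t)^{-2}\,\frac{\log^2R}{\log^2\ell}.$$
Splitting the sum at $\ell=t^{-1/4}$ shows that these terms contribute $O(\log^2R/(t\log^2t))$. If $\ell>1/(2R)$, five integrations by parts yield $|I_\ell|\les\ell^2(\ell R)^2(R/\ell t)^5$. These terms contribute $O(R^8t^{-5})=O(t^{-3})$. Negative times follow by complex conjugation.
\end{proof}

\end{document}
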